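\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Zl}{\overline{\mathbb Z}_l}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fh}{\mathfrak h}
\newcommand{\rb}{\overline\rho}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
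\newcommand{\U}{\mathrm U}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Nm}{\mathrm{Nm}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\title{Ihara's lemma for orthogonal and unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the spherical form of Ihara's lemma for the special orthogonal and unitary groups of totally definite quadratic and Hermitian spaces, in arbitrary rank. After localization at a generic maximal ideal, a nonzero mod $l$ automorphic form which is spherical at a place $v\nmid l$ generates a generic representation at $v$. Here $l$ is any odd prime and $v$ may be inert. We make no banality or Taylor--Wiles hypothesis. For odd orthogonal groups the result also holds at every paramodular level, and the $2^nn!$ degeneracy maps of $\SO_{2n+1}$ are independent modulo $l$. We deduce a level raising theorem for all these groups.
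\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ihara's lemma in rank one}

A modular form of level $N$ gives two forms of level $Np$ for each prime $p\nmid Nl$. Ihara's lemma \cite{Ih} says that they stay independent modulo $l$: the sum of the two pullback maps
$$H^1(X_0(N),\F_l)_{\fm}^{2}\longrightarrow H^1(X_0(Np),\F_l)_{\fm}$$
is injective when $\fm$ is not Eisenstein. It underlies Ribet's level raising theorem and Wiles's passage from minimal to arbitrary level. Versions for Shimura curves are proved in \cite{DT} and \cite{MS}.

For a definite quaternion algebra the proof is short. A linear relation yields a form generating a non generic representation of $\GL_2(\Q_p)$. Such a form is fixed by $\mathrm{SL}_2(\Q_p)$, so it is Eisenstein by strong approximation. In higher rank most non generic representations are infinite dimensional, and this argument does not reach them.

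\subsection{Generalisations to higher rank}

Clozel, Harris and Taylor \cite[Conjecture B]{CHT} consider a definite unitary group and a place $v$ at which it is $\GL_d(F_v)$. They conjecture that all irreducible $\GL_d(F_v)$-submodules of the non Eisenstein mod $l$ automorphic forms are generic. Their application to modularity lifting needs only the submodules generated by spherical vectors \cite[\S5.1]{CHT}. For quasi-banal $l$, Moss \cite{Mo} shows that this spherical form of the conjecture amounts to the independence of $d!$ degeneracy maps.

The known cases of the conjecture come from the geometry of Shimura varieties.
\begin{itemize}
\item Boyer \cite{Bo1} treats a case with a multiplicity freeness condition at $v$. In \cite{Bo2}, which is the starting point of this paper, he treats the limit case $q_v\equiv1\bmod l$, for $l>2(d+1)$ and under the hypotheses of an automorphy lifting theorem.
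\item Yang \cite{Ya} treats banal $l$ and regular semisimple Frobenius at $v$, under a genericity condition on $\fm$ and a condition on $F_v$.
\end{itemize}
In all of this the local group is $\GL_d$. The same question arises for orthogonal groups, beginning with $\SO_5=\mathrm{PGSp}_4$. It also arises for unitary groups at inert places, where it is raised in \cite{Ya} in view of the level raising arguments of \cite{LTXZZ}. What strong approximation gives is worked out in \cite{BGr} for $\U(3)$, and in \cite{So} for general groups with an application to $\mathrm{GSp}_4$. We know of no genericity theorem in arbitrary rank in either setting.

\subsection{Main results}

Let $l$ be an odd prime and $k=\overline\F_l$. Fix $\Ql\simeq\mathbb C$; this also fixes square roots of the residue cardinalities $q_w$. Let $F$ be a totally real field with adele ring $\A$. We consider two cases.
\begin{itemize}
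\item[(O)] $E=F$, $V$ is a totally definite quadratic space of dimension $d\geq5$, and $G=\SO(V)$.
\item[(U)] $E/F$ is a CM extension, $V$ is a totally definite Hermitian space of dimension $d\geq2$, and $G=\U(V)$.
\end{itemize}

\begin{nota}
We write $G_w=G(F_w)$. Let $S_G$ be the space of locally constant functions $G(F)\backslash G(\A^\infty)\to k$, and $S_G(K)$ its subspace of $K$-invariants. Fix a finite place $v\nmid l$ and any compact open subgroup $K^v\subset G(\A^{\infty,v})$. Let $S$ be a finite set of finite places, containing $v$ and the places above $l$, outside which $K^v$ is hyperspecial. Let $\fm$ be a maximal ideal of the spherical Hecke algebra $\mathbb T^S$ in the support of $S_G(K^v)$. It gives a Satake parameter $s_w$ for each $w\notin S$.
\end{nota}

\begin{defin}\label{def-gen}
A place $w\notin S$ is \emph{generic} if $G_w$ is split and $\alpha(s_w)\neq q_w$ in $k$ for every root $\alpha$ of $\widehat G$. If $G$ is even orthogonal we also ask that $1$ and $-1$ are not both eigenvalues of $s_w$. We call $\fm$ \emph{generic} if it has at least one generic place.
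\end{defin}

This condition is of the type used in \cite{CaSc} and \cite{Ya}. Let $\rb_\fm$ be the Galois representation attached to $\fm$. Then $\fm$ is generic as soon as $\zeta_l$ is not in the field cut out by $\mathrm{ad}\,\rb_\fm$: take $w$ with scalar Frobenius and $q_w\not\equiv1$. The representation $\rb_\fm$ is allowed to be reducible. The constant functions show that some condition is needed.

A Whittaker datum $(N,\psi)$ is called \emph{unramified} for a hyperspecial subgroup $K_v$ if $\psi$ has conductor zero, relative to $K_v$, on each simple root group. We write $\pi_{N,\psi}$ for the twisted coinvariants of $\pi$. We call $\pi$ \emph{generic} if they are nonzero for some Whittaker datum.

\begin{thm}\label{thm-main}
Suppose that $\fm$ is generic and $G_v$ is unramified. Let $K_v$ be hyperspecial and $(N,\psi)$ unramified for $K_v$. Then the natural map
$$S_G(K^vK_v)_\fm\longrightarrow S_G(K^v)_{N,\psi}$$
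is injective. In particular every nonzero element of $S_G(K^vK_v)_\fm$ generates a generic representation of $G_v$.
\end{thm}

Except for even unitary groups, invariance under a much smaller group is enough.

\begin{thm}\label{thm-para}
Suppose that $\fm$ is generic, and that $d$ is odd in case \textup{(U)}. Let $H_v\subset G_v$ be the stabilizer of an anisotropic vector. Assume that $H_v$ is split in case \textup{(O)} and unramified in case \textup{(U)}, and let $K^\flat\subset H_v$ be hyperspecial. Then $S_G(K^v)_\fm^{K^\flat}$ is torsion free over the spherical Hecke algebra of $H_v$, and each of its nonzero elements generates a generic representation of $G_v$.
\end{thm}

Every paramodular subgroup of split $\SO_{2n+1}$ contains such a $K^\flat$, see \cite{RS,Ts}. So the theorem covers paramodular forms of any conductor at $v$. The first corollary is the analogue of Ihara's original statement.

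\begin{cor}\label{cor-deg}
In Theorem \ref{thm-main} suppose that $G_v$ is $\SO_{2n+1}$ or $\GL_d$, with Weyl group $W$ and Iwahori subgroup $\Iw_v$. Let $(a_i)$ be a basis of the Bernstein subalgebra over the centre of the Iwahori--Hecke algebra. Then
$$S_G(K^vK_v)_\fm^{\oplus|W|}\longrightarrow S_G(K^v\Iw_v)_\fm,\qquad (f_i)\longmapsto\sum a_if_i$$
is injective.
\end{cor}

\begin{cor}\label{cor-raise}
In Theorem \ref{thm-main} suppose that $K^v$ has torsion free image in some $G_w$. Suppose also that some system of spherical Hecke eigenvalues at $v$ occurs both in $S_G(K^vK_v)_\fm$ and in $\Ind_P^{G_v}\chi$, where $P$ is a non minimal parabolic subgroup and $\chi$ an unramified $k$-valued character. Then there is an automorphic representation $\pi$ of $G(\A)$, trivial at infinity, with nonzero $K^v$-invariants and Hecke eigenvalues lifting $\fm$, such that the $L$-parameter of $\pi_v$ is ramified.
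\end{cor}

For split $G_v$ the hypothesis says that $\alpha(s_v)=q_v$ for some root $\alpha$. For an even unitary group at an inert place, it holds when $q_v^{\pm1}$ occur among the Satake eigenvalues.

\begin{rem}
Our results concern the submodules generated by vectors fixed by $K_v$ or $K^\flat$. A restriction of this kind is needed outside $\GL_d$, because tempered $L$-packets have non generic members. We do not treat $l=2$, symplectic groups, or the unitary groups of division algebras used in \cite{CHT,Bo2}. The endoscopic classification is used through Theorem \ref{thm-galois}.
\end{rem}

The idea of the proof is to apply the Taylor--Wiles method to an auxiliary group $H$, and to a Galois representation which we are free to choose. Suppose that $f$ is fixed by $K^\flat$ and generates a non generic representation. We restrict $f$ to the stabilizer $H$ of a rational vector. For even unitary groups we take $H=G$ instead, and multiply $f$ by a theta function. There are then four steps.
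\begin{itemize}
\item A nonzero Hecke operator $z$ of $H_v$ kills $f$, cf.\ Corollary \ref{cor-torsion}.
\item We modify $f$ away from $v$ so that $f|_H$ has a nonzero component at a maximal ideal $\fn$ with large Galois image, cf.\ \S\ref{sec-periods}. This is the step which uses the genericity of $\fm$.
\item This component lifts to every Taylor--Wiles level, and the lift is still killed by $z$, cf.\ Corollary \ref{cor-norm}.
\item The diamond operators act faithfully on the lift. So its support is too large to lie in the hypersurface $z=0$ of the deformation space, cf.\ \S\ref{sec-count}.
\end{itemize}

Several ideas come from elsewhere. Controlling local components by restriction to a subgroup is the principle of Burger and Sarnak \cite{BS}, and our pairs $(G,H)$ are those of \cite{GGP}. The mirabolic filtration for orthogonal groups goes back to \cite{GPSR} and is central in \cite{RS,Ts}. Large images are forced by auxiliary ramification as in \cite{KLS}. The final count is a finite level form of Kisin's patching argument \cite{Ki}. Patching was applied to Ihara's lemma, in a different way, in \cite{MS}.

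\section{Preliminaries}

\subsection{Unramified representations modulo $l$}\label{sec-unr}

In this subsection $G$ is one of our groups over a $p$-adic field with $p\neq l$, and it is unramified. Fix a hyperspecial subgroup $K$, a Borel subgroup $TN$ in good position, and an unramified $\psi$. Let $W$ be the relative Weyl group, $\Iw$ the Iwahori subgroup and $\Iw^+$ its pro-$p$ radical. Put $T^0=T\cap K$ and $A=k[T/T^0]$. The Satake isomorphism identifies the spherical Hecke algebra $\cH(G)$ with $A^W$. We refer to \cite{Vi} for smooth representations over $k$, and write $\ind$ for compact induction.

Let $J$ be the normalized Jacquet functor for $N$. For any smooth $\pi$ and any group $T'$ with $T\cap\Iw^+\subset T'\subset T^0$, projection gives an isomorphism
\begin{equation}\label{eq-jacquet}
\pi^{T'\Iw^+}\simeq J(\pi)^{T'}.
\end{equation}
Indeed, for $T'=T\cap\Iw^+$, Jacquet's lemma says that the right side is obtained from the left by inverting the operators $[\Iw^+t\,\Iw^+]$ with $t$ dominant. These are already invertible, because $q$ is. The general case follows by taking $T'$-invariants. In this way $T$ acts functorially on the left side. The same holds with $l$-adic coefficients. For $T'=T^0$ we recover the action of the Bernstein subalgebra $A$, which extends the action of $A^W$ on $\pi^K$.

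If $G$ is split, let $\partial:A\to A^W$ be the $A^W$-linear map given by Weyl's character formula. It is a product of Demazure operators $\partial_\alpha$. If $\widehat G$ has simply connected derived group, then
\begin{equation}\label{eq-perfect}
A\text{ is free of rank }|W|\text{ over }A^W,\text{ and }(a,b)\mapsto\partial(ab)\text{ is perfect}.
\end{equation}
This holds over $\Z$, since the Gram determinant in Steinberg's basis is a unit; see \cite{St} and \cite[1.6]{KL}.

\begin{lem}\label{lem-cs}
Let $f\in\pi^K$, and denote by $[\,\cdot\,]$ the image in $\pi_{N,\psi}$.
\begin{enumerate}
\item If $G$ is split, then $[af]=[\partial(a)f]$ for all $a\in A$.
\item If $f$ generates $\pi$ and $[f]=0$, then $\pi_{N,\psi}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider first $\pi=\ind_K^Gk$ and $f=1_K$. The classes $[tf]$, for $t\in T/T^0$ dominant and acting through $A$, form a basis of $\pi_{N,\psi}$. The Casselman--Shalika formula \cite{CS} says that $[tf]=[\chi_tf]$, where the Weyl characters $\chi_t$ form a basis of $A^W$. This identity is integral, so it holds over $k$. Hence $h\mapsto[hf]$ is an isomorphism $A^W\simeq\pi_{N,\psi}$.

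Both sides of (1) are now $A^W$-linear maps $A\to A^W$. They agree on dominant elements, which span $A$ after extension of scalars to the fraction field of $A^W$. This proves (1) in the universal case, hence in general.

For (2), the above shows that $\pi_{N,\psi}=[\cH(G)f]$. So it suffices that each $h\in\cH(G)$ be induced by an element of the centre of the category of smooth $\Zl[G]$-modules. Lift $h$ to a $\widehat G$-invariant function on $\widehat G\rtimes\Frob$ over $\Zl$, using Weyl characters if $G$ is split and characteristic polynomials otherwise. The corresponding excursion operator of \cite{FS} is central. By compatibility with parabolic induction \cite[IX.7]{FS}, it agrees with the lift of $h$ on all unramified principal series over $\Ql$, and therefore on $\ind_K^G\Zl$.
\end{proof}

\begin{lem}\label{lem-ps}
Let $G$ be split and let $s$ satisfy the conditions of Definition \ref{def-gen}. A representation generated by a nonzero spherical eigenvector with parameter $s$ has an unramified principal series as a quotient.
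\end{lem}

\begin{proof}
Let $\pi$ be an irreducible quotient. By the Iwasawa decomposition and \eqref{eq-jacquet}, $J(\pi)$ is a nonzero quotient of $A\otimes_{A^W,s}k$. So $\pi$ embeds in a principal series $I$ with parameter $s$. As $I$ is generated by $I^{\Iw}$, it is enough to show that this module over the Iwahori--Hecke algebra is simple. This is Kato's criterion \cite{Ka}; here is a proof valid over $k$.

Assume first that \eqref{eq-perfect} holds. The Iwahori--Hecke algebra is free of rank $|W|^2$ over $A^W$. In its Demazure--Lusztig representation on $A$, the element $T_\alpha+1$ acts as $\partial_\alpha\circ(1-qe^{-\alpha})$. After specialization at $s$ the elements $1-qe^{-\alpha}$ are units. So the image contains all operators $a\partial b$, and by \eqref{eq-perfect} it is the full endomorphism ring. The specialized algebra is thus a matrix algebra of size $|W|=\dim I^{\Iw}$.

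If $\widehat G=\SO_{2n}$, the algebra is the even part of the $\Z/2$-graded algebra attached to $\mathrm{Spin}_{2n}$. The centralizer of $s$ is connected, so the two lifts of $s$ to $\mathrm{Spin}_{2n}$ are not conjugate. They give non isomorphic simple modules which are twists of each other. By Clifford theory their restriction is simple.
\end{proof}

\subsection{Galois representations}\label{sec-galois}

Let $G$ be a definite orthogonal or unitary group over $F$, where we now also allow $\SO_4$. Let $\widehat G\subset\GL_n$ be the standard representation. Call an irreducible representation $\xi$ of $G(F\otimes\mathbb R)$ \emph{very regular} if, at each real place, any two of the $n$ entries of its infinitesimal character differ by at least $2$.

\begin{thm}\label{thm-galois}
Let $\sigma$ be an automorphic representation of $G(\A)$ of very regular weight $\xi$. There is a semisimple representation $\rho_\sigma:\Gal_E\to\GL_n(\Ql)$ with the following properties.
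\begin{enumerate}
\item It is de Rham, with distinct Hodge--Tate weights depending only on $\xi$.
\item At every finite place, its Frobenius semisimple Weil--Deligne representation is the standard transfer of the $L$-parameter of $\sigma$, twisted by $|\cdot|^b$. Here $b=-\frac12$, $0$, $\frac{1-n}2$ for $\widehat G=\Sp_n$, $\SO_n$, $\GL_n$.
\item If $\rho_\sigma$ is irreducible, it comes from a homomorphism of $\Gal_F$ into $\mathrm{GSp}_n$, $\mathrm O_n$ or the group $\mathcal G_n$ of \cite{CHT} respectively, with multiplier independent of $\sigma$. This homomorphism is odd: the dimension of the subspace of $\mathrm{Lie}\,\widehat G$ fixed by a complex conjugation is the number of positive roots.
\end{enumerate}
\end{thm}

This is a combination of known results. The regularity of $\xi$ forces the Arthur parameter of $\sigma$ to be generic. So $\sigma$ transfers to $\GL_n$ compatibly at all places, by \cite{Ar}, \cite[Theorems 2.1, 2.6]{CZ} and \cite[Theorems 3.16, 3.17]{Is}. The inputs left open in \cite{Ar} are supplied by \cite{AGIKMS,HD}. Then (1) and (2) follow from \cite[Theorem 2.1.1]{BLGGT} and \cite{Ca}, and (3) follows from \cite{BC,CLH}. See also \cite[\S2]{PW}.

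We use two consequences. First, the parameters of the representations of $G_w$ having a vector fixed by a given open subgroup have finitely many restrictions to inertia. Indeed each comes from a discrete series of a Levi subgroup, of bounded level, and there are finitely many of those up to unramified twist.

Second, let $S_\xi(U)$ be the module of integral automorphic forms of weight $\xi$ and level $U$. If $U$ is small enough above $l$, then
\begin{equation}\label{eq-weight}
S_\xi(U)\otimes k\simeq S_G(U)^{\oplus\dim\xi},
\end{equation}
compatibly with Hecke operators away from $l$. So every mod $l$ eigensystem $\fm$ lifts to weight $\xi$, and has a semisimple Galois representation $\rb_\fm$.

\subsection{Theta functions modulo $l$}\label{sec-theta}

This subsection concerns case (U) with $d$ even. Choose a totally imaginary $\delta\in E^\times$, and a unitary Hecke character $\mu$ of $E$ restricting to the quadratic character of $E/F$. The form $\tr_{E/\Q}(\delta\langle x,y\rangle)$ makes $V$ a symplectic space over $\Q$. These data define a Weil representation of $G(\A)$ and of the adelic Heisenberg group of $V$. Its theta distribution is $G(F)$-invariant.

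Away from $l$ and $\infty$, the Heisenberg group is a union of compact subgroups of pro-order prime to $l$. So the $\Zl$-valued functions in a Schr\"odinger model form its only stable lattice up to homothety, and this lattice has irreducible reduction. The group $G_w$ preserves the lattice. For non split $w$ this holds because $G_w$ is generated by compact subgroups. For split $w$ it follows from the formula recalled in Lemma \ref{lem-deriv}, because $\mu|\cdot|^{1/2}$ is algebraic. We denote the reduction by $\omega=\bigotimes'_{w\nmid l\infty}\omega_w$. The reductions of the values $\mu_w(\varpi_w)$ at unramified places lie in one finite field.

\begin{prop}\label{prop-theta}
There are a compact open subgroup $K_l\subset G(F\otimes\Q_l)$ and a linear form $\theta:\omega\to k$, invariant under $G(F)\cap K_l$, with the following property. For every prime $p\neq l$ and every nonzero $\phi\in\omega$, there is an element $u$ of the Heisenberg group of $V\otimes\Q_p$ with $\theta(u\phi)\neq0$.
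\end{prop}

\begin{proof}
The space $V\otimes\mathbb R$ has a complex structure, given by a CM type of $E$, for which the symplectic form is a Riemann form. Let $\Lambda\subset V$ be a self-dual $\Z$-lattice. Then $(V\otimes\mathbb R)/\Lambda$ is a principally polarized abelian variety of CM type. So it extends to an abelian scheme $\mathcal A$ over $\Zl$. Choose a rigidified symmetric line bundle $\mathcal L$ defining the polarization, and put
$$\Omega=\varinjlim_{l\nmid n}H^0(\mathcal A,[n]^*\mathcal L).$$

We use Mumford's theory and its comparison with analytic theta functions \cite[\S\S3--5]{Mu}. The Heisenberg group away from $l\infty$ acts on $\Omega$, lifting the translations by torsion points, and $\Omega\otimes\mathbb C$ is its irreducible representation. Evaluation at the origin is, up to a scalar, the theta distribution applied to $\phi\otimes\phi_l\otimes\phi_\infty$. Here $\phi_l$ is the vector fixed by $\Lambda\otimes\Z_l$, and $\phi_\infty$ is the Gaussian.

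By uniqueness of the lattice, $\Omega\otimes k\simeq\omega$. Let $\theta$ be evaluation at the origin of $\mathcal A_k$. The compact group $G(F\otimes\mathbb R)$ acts on $\phi_\infty$ by an algebraic character. If $K_l$ is small, it fixes $\phi_l$, and this character reduces to $1$ on $G(F)\cap K_l$. This gives the invariance.

Finally, a nonzero $\phi$ is a nonzero section of a line bundle on $\mathcal A_k$. Its values at the $p$-power torsion points are, up to units, among the numbers $\theta(u\phi)$. These points are Zariski dense.
\end{proof}

By weak approximation, $G(F)\backslash G(\A^\infty)/K_l=(G(F)\cap K_l)\backslash G(\A^{\infty,l})$. So the formula $\theta_\phi(g)=\theta(g\phi)$ defines a $G(\A^{\infty,l})$-equivariant map $\omega\to S_G$.

\section{Restriction and the mirabolic filtration}\label{sec-local}

\begin{nota}
The \emph{Fourier--Jacobi case} is (U) with $d$ even. There we put $V^\flat=V$ and $H=G$, and $\omega$ is as above. The other cases form the \emph{Bessel case}. There $H$ is the stabilizer of an anisotropic vector $\mathbf e$, $V^\flat=\mathbf e^\perp$, and $\omega=k$ is trivial. We have $\widehat H=\Sp_{2m}$ or $\SO_{2m}$ with $m\geq2$ in case (O), and $\widehat H=\GL_{2m}$ in case (U).
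\end{nota}

In this section we work at a finite place $w\nmid l$, which we drop from the notation. Let $\pi$ be a smooth $k[G]$-module, and view $\Sigma=\pi\otimes\omega$ as a representation of $H$.

\subsection{The Jacquet module of $\Sigma$}

Assume that $H$ is split in case (O) and unramified in case (U). We define a parabolic subgroup $\GL(X)Z$ of $H$, and put $r=\dim X$.
\begin{itemize}
\item At a split place in case (U), $H=\GL(X)$, $Z=1$ and $r=2m$.
\item Otherwise $X\subset V^\flat$ is maximal isotropic, $Z$ is the unipotent radical of its stabilizer, and $r=m$.
\end{itemize}
Fix a basis $x_1,\dots,x_r$ of $X$. Let $T$ be the diagonal torus of $\GL(X)$, which is a maximal torus of $H$. Let $t_i\in T$ multiply $x_i$ by a uniformizer $\varpi$, and put $t_I=\prod_{i\in I}t_i$. Let $U_j$ be the unipotent radical of the stabilizer in $G$ of $\langle x_1,\dots,x_j\rangle$. From now on $J$ is the Jacquet functor of $H$.

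We use the derivatives $\tau^{(i)}$ of \cite{BZ}, \cite[III.1]{Vi} for the mirabolic group $\mathcal M=\GL(X)\ltimes X\subset\GL_{r+1}$. Up to a twist, the $\GL_j$-module $\tau^{(r+1-j)}$ is the space of coinvariants of $\tau$ for the group of unipotent upper triangular matrices with trivial upper left $j\times j$ block, and the character $\psi_0(\sum_{i>j}n_{i,i+1})$. Here $\psi_0$ is a fixed additive character.

\begin{lem}\label{lem-deriv}
The action of $\GL(X)$ on $\tau=\Sigma_Z$ extends to $\mathcal M$. One has $\tau^{(r+1)}=\pi_{N,\psi}$ for a Whittaker datum $(N,\psi)$ of $G$. For $1\leq j\leq r$, the $\GL_j$-module $\tau^{(r+1-j)}$ is a quotient of $\pi_{U_j}$, twisted by a power of $|\det|^{1/2}$ and, in the Fourier--Jacobi case, by $\mu\circ\det$.
\end{lem}

\begin{proof}
In the Bessel case with $G=\GL_{r+1}$, restrict $\pi$ to $\mathcal M$.

In the other Bessel cases, $u\mapsto u\mathbf e-\mathbf e$ is a surjective homomorphism $U_r\to X$ with kernel $Z$. So $\GL(X)U_r/Z\simeq\mathcal M$ acts on $\pi_Z$. The preimage of the group defining $\tau^{(r+1-j)}$ contains $U_j$, and the character is trivial on $U_j$. For $j=0$ the preimage is a maximal unipotent subgroup of $G$. Its character is non degenerate because $\mathbf e$ is anisotropic.

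In the Fourier--Jacobi case, $X$ is a Lagrangian subspace of $V$, and $\omega=C_c^\infty(X^*)$. The group $\GL(X)$ acts by linear substitutions, twisted by $\mu(\det)|\det|^{1/2}$. The subgroup $X$ of the Heisenberg group acts by multiplication by linear characters; we let it act trivially on $\pi$. An element of $Z$ is given by a map $b:X^*\to X$, and acts by multiplication by an additive character of $\langle by,y\rangle$. The actions of $X$ and $Z$ commute, so $\mathcal M$ acts on $\Sigma_Z$.

The coinvariants of $\tau$ for a character of $X$ form the fibre at the corresponding point of $X^*$. The fibre at $0$ is $\pi_Z=\pi_{U_r}$. The fibre at $x_r^*$ is $\pi_{Z,\psi'}$, where $\psi'$ depends only on $\langle bx_r^*,x_r^*\rangle$. The character $\psi'$ is trivial on $Z\cap U_j$ for $j<r$. If $Z\neq1$, it is nontrivial on the simple root group contained in $Z$. Taking the remaining coinvariants gives the claim.
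\end{proof}

\begin{rem}
Suppose that $G$ is unramified and that $(N,\psi)$ is unramified for $K$. Then the datum of the lemma can be made conjugate to $(N,\psi)$, in the following way. Scale the form so that $K$ stabilizes a non degenerate lattice. In the Bessel case one can take $\mathbf e$ proportional to a lattice vector of unit length, orthogonal to $X\oplus X^*$; then $K^\flat=K\cap H$ is hyperspecial. In the Fourier--Jacobi case take $\mu$ unramified, and $\delta$ such that $\psi'$ has conductor zero; then $K^\flat=K$ fixes the characteristic function $\phi^0\in\omega$ of the standard lattice. In the Bessel case we put $\phi^0=1$.
\end{rem}

\begin{prop}\label{prop-filt}
Suppose that a polynomial $\Phi$ annihilates the central element $\varpi\in\GL_j$ on $\tau^{(r+1-j)}$ for $1\leq j\leq r$. Then there is an exact sequence of $T$-modules
$$0\longrightarrow C_c^\infty(T)\otimes\pi_{N,\psi}\longrightarrow J(\Sigma)\longrightarrow C\longrightarrow0,$$
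where $C$ is killed by $\prod_{\emptyset\neq I\subset\{1,\dots,r\}}\Phi(c_It_I)$ for certain powers $c_I$ of $q^{1/2}$.
\end{prop}

\begin{proof}
Let $\Gamma_i$ be the compactly induced Gelfand--Graev representation of $\GL_i$. Restrict the Bernstein--Zelevinsky filtration of $\tau$ to $\GL_r$. Its smallest term is $\Gamma_r\otimes\tau^{(r+1)}$. For $1\leq j\leq r$, the other graded pieces are parabolically induced from $\tau^{(r+1-j)}\boxtimes\Gamma_{r-j}$, up to powers of $|\det|^{1/2}$.

Apply the exact Jacquet functor of $\GL_r$. Only the open Bruhat cell contributes to the Jacquet module of $\Gamma_r$, because on any other cell a simple root group acts on the fibre by a nontrivial character. The open cell gives $C_c^\infty(T)$. By the geometric lemma, the Jacquet module of the $j$-th piece has a filtration indexed by the subsets $I$ of size $j$. On the graded piece indexed by $I$, the element $t_I$ acts through $\varpi\in\GL_j$, up to a power of $q^{1/2}$.
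\end{proof}

\subsection{Torsion and norm relations}

\begin{cor}\label{cor-torsion}
Suppose that $\pi$ is admissible and finitely generated, and that $\pi_{N,\psi}=0$. If $K^\flat\subset H$ is hyperspecial, then a nonzero element of $\cH(H)$ kills $\Sigma^{K^\flat}$.
\end{cor}

\begin{proof}
Each $\pi_{U_j}$ is admissible and finitely generated over the Levi subgroup, in which $\varpi\in\GL_j$ is central. So a nonzero $\Phi$ as above exists. Thus $J(\Sigma)=C$ is killed by a nonzero polynomial in the $t_i$. The product of its conjugates under the Weyl group is a nonzero element of $\cH(H)$. It kills $\Sigma^{K^\flat}$ by \eqref{eq-jacquet}.
\end{proof}

Suppose now that $G$ and $H$ are split and that $q\equiv1\bmod l$. Let $\Delta$ be the largest quotient of $T^0$ of $l$-power order. Let $\Iw_1$ be the kernel of the map from the Iwahori subgroup $\Iw$ of $H$ to $\Delta$. Write $\Nm\in k[\Delta]$ for the sum of the elements of $\Delta$. For an even integer $\kappa>0$, and $W_G$ the Weyl group of $G$, put
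\begin{equation}\label{eq-euler}
\cE=\prod_{I\neq\emptyset}(t_I^\kappa-1)^{|W_G|}.
\end{equation}

\begin{cor}\label{cor-norm}
Suppose that $\pi$ is generated by a spherical eigenvector whose parameter $s$ satisfies $s^\kappa=1$. In the Fourier--Jacobi case suppose also that $\mu$ is unramified and $\mu(\varpi)^\kappa=1$. Then $\cE\cdot\Sigma^{\Iw}\subset\Nm\cdot\Sigma^{\Iw_1}$.
\end{cor}

\begin{proof}
By the Iwasawa decomposition, the image of the spherical vector generates $\pi_{U_j}$ over the Levi subgroup $M_j$. On this image $\cH(G)$ acts through $\cH(M_j)$. Let $t\in\cH(M_j)$ be the $\kappa$-th power of $\varpi\in\GL_j$. It is a root of $\prod_{\mathsf w\in W_G}(Y-\mathsf w t)\in\cH(G)[Y]$, and this polynomial specializes at $s$ to $(Y-1)^{|W_G|}$. As $t$ is central, $(t-1)^{|W_G|}$ kills $\pi_{U_j}$.

Since $q^{1/2}=\pm1$ in $k$, Proposition \ref{prop-filt} now shows that $\cE$ kills $C$. So $\cE J(\Sigma)^{T^0}$ lies in $(C_c^\infty(T)\otimes\pi_{N,\psi})^{T^0}$. This is the space of $\Delta$-invariants in the free $k[\Delta]$-module $(C_c^\infty(T)\otimes\pi_{N,\psi})^{T\cap\Iw_1}$, so it consists of norms. Conclude by \eqref{eq-jacquet}.
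\end{proof}

\subsection{Depth zero types}

Here the residue characteristic is odd, $V$ and $V^\flat$ have good reduction, and $G$ is split. Consider a list $\Theta$ of $2m$ characters of tame inertia, of order prime to $l$, of one of the following kinds.
\begin{enumerate}
\item $H$ is split, and $\Theta$ consists of $\chi_1,\dots,\chi_r$ with $\chi_i^q=\chi_i$, together with their inverses in case (O).
\item $H$ is split, and $\Theta$ consists of $\chi,\chi^q,\dots,\chi^{q^{r-1}}$ with $\chi^{q^r}=\chi$, together with their inverses in case (O).
\item We are in case (O), $H$ is non split if $\dim V^\flat$ is even, and $\Theta$ consists of $\chi_1^{\pm1},\dots,\chi_{m-1}^{\pm1},\eta^{\pm1}$ with $\chi_i^q=\chi_i$ and $\eta^q=\eta^{-1}$.
\end{enumerate}

\begin{lem}\label{lem-types}
Suppose that the members of $\Theta$ are distinct. There is an idempotent $e$ in the Hecke algebra of $H$ over $\Zl$ such that:
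\begin{itemize}
\item[(a)] if $\sigma$ is an irreducible $\Ql$-representation with $e\sigma\neq0$, then its parameter restricts to inertia as a sum of characters whose reductions form the list $\Theta$;
\item[(b)] if $\pi$ has an unramified principal series as a quotient, then $e\Sigma\neq0$.
\end{itemize}
\end{lem}

\begin{proof}
For kinds (1) and (2) let $M=\GL(X)$. For kind (3) take instead $X$ isotropic of dimension $m-1$. Its stabilizer in $H$ is $MZ$ with $M=\GL(X)\times H_0$, where $H_0$ is $\mathrm{PGL}_2$ or an anisotropic $\SO_2$. Let $\mathsf M=M(\F_q)$.

The list $\Theta$ corresponds to a maximal torus $\mathsf T$ of $\mathsf M$ and a character $\vartheta$ of $\mathsf T$ in general position. By \cite{BM}, the irreducible Deligne--Lusztig characters $\pm R_{\mathsf T}(\vartheta\vartheta')$, for $\vartheta'$ of $l$-power order, form a union of $l$-blocks. Let $e$ be its idempotent, inflated to the parahoric subgroup of $H$ with reductive quotient $\mathsf M$.

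(a) By \cite[\S6]{MP}, $\sigma$ is a subquotient of a representation induced from a depth zero supercuspidal representation attached to some $(\mathsf T,\vartheta\vartheta')$. The Levi subgroup here is a product of general linear groups and possibly $H_0$, and the parameter of the supercuspidal representation is the usual tame one. Since the members of $\Theta$ are distinct, no nontrivial element of the relative Weyl group fixes its inertial class. So the induced representation is irreducible, and its parameter is that of the inducing representation.

(b) We may assume that $\pi$ is a principal series. By Jacquet's lemma it suffices to show that $e$ is nonzero on the depth zero part of $\Sigma_Z$. For kinds (1) and (2), $\Sigma_Z$ contains $\Gamma_r$, since $\pi_{N,\psi}\neq0$. The depth zero part of $\Gamma_r$ contains the Gelfand--Graev representation of $\mathsf M$. This is the reduction of a representation containing $\pm R_{\mathsf T}(\vartheta)$.

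For kind (3), the argument of Lemma \ref{lem-deriv} shows that $\Sigma_Z$ contains $\Gamma_{m-1}\boxtimes\pi_{N',\psi'}$. Here $N'$ is the radical of a parabolic subgroup of $G$ with Levi subgroup $\GL_1^{m-1}\times G_0$, and $H_0\subset G_0$ fixes the character $\psi'$. The open Bruhat cell gives an $H_0$-equivariant embedding of an unramified principal series of $G_0$ into $\pi_{N',\psi'}$. Its depth zero part consists of the functions on the flag variety of $G_0$ over $\F_q$.

If $H_0=\SO_2$, this variety is $\mathbb P^1$, and $H_0(\F_q)$ acts simply transitively on its points. If $H_0=\mathrm{PGL}_2$, it is $\mathbb P^1\times\mathbb P^1$, and there is an orbit whose stabilizer is the split torus. In characteristic zero, the permutation representation on this orbit contains every cuspidal representation. In both cases $e\Sigma_Z\neq0$.
\end{proof}

\section{Periods with large Galois image}\label{sec-periods}

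The main results will follow from the next theorem, whose proof ends in \S\ref{sec-count}.

\begin{thm}\label{thm-tf}
Suppose that $\fm$ is generic, and that $H_v$ is split in case \textup{(O)} and unramified in case \textup{(U)}. Let $K^\flat\subset H_v$ be hyperspecial. Then $(S_G(K^v)_\fm\otimes\omega_v)^{K^\flat}$ is torsion free over $\cH(H_v)$.
\end{thm}

Suppose instead that a nonzero $z\in\cH(H_v)$ kills a nonzero element $x_0$ of this module. We may assume that $x_0$ is an eigenvector for $\mathbb T^S$. If $H_v$ is even orthogonal, multiply $z$ by its conjugate under the outer automorphism. Then in all cases $z$ is a polynomial in the coefficients of the characteristic polynomial of the Satake parameter and in the inverse of its determinant. For inert $v$ we mean here the parameter of the base change.

\subsection{The period map}

Let $L_0/F$ be a finite Galois extension which contains $E$ and $\zeta_l$, trivializes $\rb_\fm$, and splits the quasi-split form of $G$. Whether a place is generic depends only on its Frobenius class in $L_0$. We take $L_0$ unramified outside $S$. By Chebotarev's theorem, $\fm$ stays generic when $S$ is enlarged.

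In the Bessel case, choose $\mathbf e\in V$ close to the given vector at $v$. By Witt's theorem its stabilizer in $G_v$ is conjugate to $H_v$. After translating $x_0$, we may thus assume that $H_v$ comes from a group $H$ over $F$. Let $F_H$ be the splitting field of the quasi-split form of $H$. When $H$ is even orthogonal, we also make $\langle\mathbf e,\mathbf e\rangle$ a uniformizer at some odd place outside $S$ where $V$ has good reduction. Then $F_H$ is a quadratic extension not contained in $L_0$.

Put $\Sigma=S_G\otimes\omega$. Define an $H(\A^{\infty,l})$-equivariant map
$$\cP:\Sigma\longrightarrow S_H$$
by $\cP(f)=f|_{H(\A^\infty)}$ in the Bessel case, and by $\cP(f\otimes\phi)=f\theta_\phi$ in the Fourier--Jacobi case. Fix a prime $p_0\neq l$, not below $v$, such that $G$ is split at some place above $p_0$.

\begin{lem}\label{lem-nonzero}
For every nonzero $x\in\Sigma$ there is an element $u$ with $\cP(ux)\neq0$. Here $u$ lies in $G(F\otimes\Q_{p_0})$ in the Bessel case, and in the Heisenberg group of $V\otimes\Q_{p_0}$ in the Fourier--Jacobi case.
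\end{lem}

\begin{proof}
Consider the Bessel case. By strong approximation, the closure of $G(F)G(F\otimes\Q_{p_0})$ contains the kernel of the spinor norm, or of the determinant, on $G(\A^\infty)$. This homomorphism has the same image on $H(\A^\infty)$ as on $G(\A^\infty)$. So $G(F)H(\A^\infty)G(F\otimes\Q_{p_0})$ is dense, and $x$ cannot vanish on it.

In the Fourier--Jacobi case write $x=\sum f_i\otimes\phi_i$ with the $\phi_i$ linearly independent. By weak approximation there is $g\in G(\A^{\infty,l})$ with $\phi=\sum f_i(g)\phi_i\neq0$. We have $\cP(ux)(g)=\theta(gug^{-1}\cdot g\phi)$. Now apply Proposition \ref{prop-theta}.
\end{proof}

Enlarge $S$ so that it contains the places above $2p_0$, and so that all our data have good reduction outside $S$.

\begin{nota}
For a finite set $S'\supset S$, let $\Sigma(S')$ be the space of $x\in\Sigma$ such that:
\begin{itemize}
\item $x$ is fixed by $K^\flat$ and killed by $z$;
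\item for each $w\notin S'$ one has $x=x^w\otimes\phi^0_w$, where $x^w\in S_G\otimes\bigotimes'_{w'\neq w}\omega_{w'}$ is a spherical eigenvector for $G_w$ with parameter $s_w$.
\end{itemize}
\end{nota}

The vector $x_0$ shows that $\Sigma(S)\neq0$. Let $x\in\Sigma(S')$ and $w\notin S'$, and let $\pi$ be the $G_w$-module generated by $x^w$. Then $\pi\otimes\omega_w\subset\Sigma(S'\cup\{w\})$, and its elements share the invariance properties of $x$ at the other places. So the results of \S\ref{sec-local} can be applied one place at a time.

The eigenvalues of all the $s_w$ lie in one finite field. Choose an even $\kappa$ such that $s_w^\kappa=1$, and $\mu_w(\varpi_w)^\kappa=1$ in the Fourier--Jacobi case, at all $w\notin S$ where $G$ is split. From now on $r$ is the rank of $\widehat H$, and $\cE$ is given by \eqref{eq-euler}.

Form the product of the translates of $\cE$ under all permutations of the $t_i$, using signed permutations in case (O). It is a polynomial in the coefficients of the characteristic polynomial on $\widehat H$. Multiply it by the discriminant of the characteristic polynomial, and call the result $D$. Thus $D$ is a polynomial in the matrix entries which does not vanish identically on $\widehat H$. Fix an integer $a>2\deg D+2$.

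\subsection{Forcing the image}

Call $g\in\widehat H(k)$ \emph{general} if it has the following form. Its eigenvalues are $\zeta^a,\zeta^{a^2},\dots,\zeta^{a^r}$, together with their inverses in case (O), where $\zeta$ has prime order greater than $2a^{r+1}$. Such a $g$ lies in a unique maximal torus $T_g$. The characters of $T_g$ whose exponents have absolute value less than $a/2$ take distinct values at $g$. By independence of characters, a linear combination of them which vanishes on $\langle g\rangle$ is zero.

\begin{prop}\label{prop-image}
There are a finite set $S'\supset S$, a vector $x\in\Sigma(S')$, and a maximal ideal $\fn$ of the spherical Hecke algebra of $H$ outside $S'$, such that:
\begin{enumerate}
\item the component $\cP(x)_\fn$ is nonzero;
\item $\rb_\fn$ is irreducible, and the inertia group at some place prime to $l$ and unramified in $L_0F_H$ has image generated by a general element $g$;
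\item the tori $T_{g'}$, for $g'$ conjugate to $g$ under $\rb_\fn(\Gal_E)$, generate $\widehat H$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1: choice of places.} Let $L$ be the compositum of $L_0F_H$ with all extensions of $E$ of degree at most $2m$ which are unramified at the finite places outside $S$. It is finite and Galois over $F$. Choose distinct primes $p_1,p_2>\max(2a^{r+1},2m,l)$, unramified in $L$, with $p_2\equiv1\bmod r$. Then $\Q(\zeta_{p_1p_2})$ is linearly disjoint from $L$.

By Chebotarev's theorem there are distinct generic places $w_i\notin S$, all with $q_{w_i}\equiv1\bmod p_1$, as follows.
\begin{itemize}
\item The group $H$ is split at $w_1$ and $w_2$. Chosen places of $E$ above them have the same Frobenius class in $\Gal(L/E)$. The order of $q_{w_2}$ modulo $p_2$ is $r$.
\item In case (O) there is a third place $w_3$, with $q_{w_3}\equiv-1\bmod p_2$. It is inert in $F_H$ if $H$ is even orthogonal.
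\end{itemize}
At $w_i$ take a list $\Theta$ of kind $(i)$. For kinds (1) and (3), let $\chi_j$ be the $a^j$-th power of a character of order $p_1$, and let $\eta$ have order $p_2$. For kind (2), let $\chi$ have order $p_1p_2$. Each list has distinct members. Let $e$ be the product of the idempotents given by Lemma \ref{lem-types}, and let $S'$ be the union of $S$ and the $w_i$.

By Lemmas \ref{lem-ps} and \ref{lem-types}(b), there is a nonzero $x\in\Sigma(S')$ with $ex=x$. By Lemma \ref{lem-nonzero} we may assume that $\cP(x)\neq0$. Choose $\fn$ satisfying (1). By \eqref{eq-weight}, $\fn$ lifts to an automorphic representation $\sigma$ of very regular weight with $e\sigma\neq0$.

Put $\rb=\rb_\fn$. By Lemma \ref{lem-types}(a) and Theorem \ref{thm-galois}, inertia at $w_i$ acts in $\rb$ tamely, with the distinct characters of the chosen list. It therefore acts diagonalizably, and Frobenius permutes the eigenlines as the $q$-th power map permutes the characters. A generator $g$ of the image of inertia at $w_1$ has the eigenvalues of a general element.

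\textit{Step 2: irreducibility.} Let $\Gamma$ be the normal subgroup of $\rb(\Gal_E)$ generated by $g$. By Clifford's theorem it acts semisimply on $k^{2m}$. There are no multiplicities, since $g$ has distinct eigenvalues. We show that there is only one irreducible summand.

The group $\Gal_E$ permutes the summands, of which there are at most $2m$. Inertia above the $w_i$ has image of order dividing $p_1p_2$, so it fixes each summand. Hence this action factors through $\Gal(L/E)$. Frobenius at $w_1$ fixes every eigenline of $g$, so it fixes every summand. The same then holds for the decomposition group at $w_2$. In case (U) this group acts irreducibly, and we are done.

In case (O) it has two constituents, and neither is self-dual on inertia. So if $\Gamma$ is reducible, there are exactly two summands $B$ and $B'$. On $\Gal_L$ they are irreducible, their sum is self-dual, and $B$ is not self-dual. Therefore $B'\simeq B^\vee$ on $\Gal_L$. At $w_3$, the eigenlines of $\eta$ and $\eta^{-1}$ then lie in different summands. Frobenius at $w_3$ exchanges these lines, so it exchanges $B$ and $B'$. But it fixes the eigenline of $\chi_1$, which exists because $m\geq2$. This is a contradiction.

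So $\rb$ is irreducible. It then carries the polarization of Theorem \ref{thm-galois}(3), and $g\in\widehat H(k)$. This proves (2).

\textit{Step 3: generation.} The subgroup generated by the $T_{g'}$ is closed, connected and of maximal rank. It contains $\Gamma$, so it is irreducible, hence reductive. The $2m$ weights have the same length, so its Weyl group permutes them transitively. The only proper root subsystem with this property is $D_m\subset C_m$. It is excluded because $l$ is odd: the commutator of the root groups of $\epsilon_1\pm\epsilon_2$ is the root group of $2\epsilon_1$. This proves (3).
\end{proof}

\subsection{Taylor--Wiles places}

Keep $S'$, $x$, $\fn$ and $\rb=\rb_\fn$. Let $\fh=\mathrm{Lie}\,\widehat H$, with the adjoint action of $\Gal_F$. As $l$ is odd, $\fh$ is self-dual under the trace form, and it is a direct summand of $\mathfrak{gl}_{2m}$. Also $H^0(\Gal_F,\fh)=0$.

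Let $F'/F$ be the extension of degree at most two which splits the quasi-split forms of $G$ and $H$, and put $F_\infty=F'(\zeta_{l^\infty})$. Then $\Gamma\subset\rb(\Gal_{F_\infty})\subset\widehat H(k)$.

\begin{lem}\label{lem-cocycle}
Let $c:\Gal_{F_\infty}\to\fh$ be a continuous cocycle with nonzero class. There is $\gamma\in\Gal_{F_\infty}$ with $D(\rb(\gamma))\neq0$ and $\tr(c(\gamma)\rb(\gamma))\neq0$.
\end{lem}

\begin{proof}
Let $\widetilde\rho=(1+\varepsilon c)\rb$, a representation over $k[\varepsilon]/(\varepsilon^2)$. Write $\tr_\varepsilon$ for the coefficient of $\varepsilon$ in the trace. Suppose that $D(\rb(\gamma))\tr_\varepsilon\widetilde\rho(\gamma)=0$ for all $\gamma$.

By Proposition \ref{prop-image}(3) there are conjugates $g_1,\dots,g_n$ of $g$ with $T_{g_1}\cdots T_{g_n}=\widehat H$. Choose $\gamma_i\in\Gal_{F_\infty}$ with $\rb(\gamma_i)=g_i$. After replacing $\gamma_i$ by a suitable power, $\widetilde\rho(\gamma_i)$ has order prime to $l$. It then equals $y_ig_iy_i^{-1}$ for some $y_i\equiv1\bmod\varepsilon$.

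Fix $\gamma$, and consider the two functions on $\prod T_{g_i}$ given by
$$\Phi_1(\tau)=D\bigl(\rb(\gamma)\tau_1\cdots\tau_n\bigr),\qquad
\Phi_2(\tau)=\tr_\varepsilon\bigl(\widetilde\rho(\gamma)\,y_1\tau_1y_1^{-1}\cdots y_n\tau_ny_n^{-1}\bigr).$$
Their product vanishes on $\prod\langle g_i\rangle$. It is a Laurent polynomial whose exponents have absolute value at most $\deg D+1<a/2$. Since the $g_i$ are general, it is zero. But $\Phi_1\neq0$, so $\Phi_2=0$. Taking $\tau=1$ gives $\tr_\varepsilon\widetilde\rho(\gamma)=0$.

Thus $\widetilde\rho$ and $\rb$ have the same trace. As $\rb$ is irreducible on $\Gal_{F_\infty}$, Carayol's lemma shows that $c$ is a coboundary in $\mathfrak{gl}_{2m}$. It is then a coboundary in $\fh$, a contradiction.
\end{proof}

\begin{cor}\label{cor-tw}
There is an integer $h$ such that, for every $n\geq1$, there is a set $Q$ of $h$ places $\lambda\notin S'$, split in $F'(\zeta_{l^n})$, with $D(\rb(\Frob_\lambda))\neq0$ and
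$$\dim\ker\Bigl(H^1(\Gal_{F,S'},\fh(1))\to\bigoplus_{\lambda\in Q}H^1(F_\lambda,\fh(1))\Bigr)\leq\dim H^0(\Gal_F,\fh(1)).$$
\end{cor}

\begin{proof}
For $\gamma\in\Gal_{F_\infty}$, the map $c\mapsto\tr(c(\gamma)\rb(\gamma))$ is a linear form on $H^1(\Gal_{F,S'},\fh(1))$. It vanishes on the classes which are trivial on the closed subgroup generated by $\gamma$. By the lemma there are $\gamma_1,\dots,\gamma_h$ with $D(\rb(\gamma_i))\neq0$ such that the common kernel of these forms restricts to zero on $\Gal_{F_\infty}$. Choose places whose Frobenius elements approximate the $\gamma_i$.

It remains to bound the kernel of restriction, which is $H^1(\Gal(F_\infty/F),\mathfrak z(1))$. Here $\mathfrak z$ is the space of scalars in $\fh$. The group $\Gal(F_\infty/F)$ is the product of $\Z_l$, acting trivially on $\mathfrak z(1)$, and a group of order prime to $l$. So this $H^1$ has the same dimension as $H^0(\Gal_F,\fh(1))$.
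\end{proof}

\section{Proof of Ihara's lemma}

\subsection{The dimension count}\label{sec-count}

We now finish the proof of Theorem \ref{thm-tf}. Fix a very regular weight $\xi$ for $H$. Choose a level $U=\prod U_w$ which fixes $\cP(x)$, is hyperspecial outside $S'$, and has $U_v=K^\flat$. Take it so small above $l$ that $U$ is neat and \eqref{eq-weight} holds.

Let $\cO$ be the ring of integers of a finite extension of $\Q_l$, with uniformizer $\varpi$. We take it large enough that $\xi$, $\fn$, $z$, $\rb$, the eigenvalues of $\rb$ and the $q_w^{1/2}$ for $w\nmid l$ are defined over $\cO$ or its residue field. It does not depend on the sets $Q$ below.

\medskip\noindent\textit{Step 1: the modules.} Let $n\geq1$, and let $Q$ be given by Corollary \ref{cor-tw}. Let $U_0(Q)$ and $U_1(Q)$ be obtained from $U$ by placing $\Iw$ and $\Iw_1$ at each $\lambda\in Q$. Their quotient $\Delta_Q$ is a product of $rh$ cyclic $l$-groups of order at least $l^n$.

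Decompose $\cP(x)_\fn\in S_H(U_0(Q))$ into generalized eigenspaces for the tori $T_\lambda$, $\lambda\in Q$, acting through \eqref{eq-jacquet}. Choose an eigenvalue $\beta=(\beta_\lambda)$ with nonzero component. By Theorem \ref{thm-galois}, $\beta_\lambda$ has the eigenvalues of $\pm\rb(\Frob_\lambda)$. These are distinct, and $\cE(\beta_\lambda)\neq0$, because $D(\rb(\Frob_\lambda))\neq0$.

Let $M_Q$ be the localization of the $\cO$-module $S_\xi(U_1(Q))$ at $\beta$ and at the ideal induced by $\fn$ outside $S'\cup Q$. As $U$ is neat, $M_Q$ is free over $\cO[\Delta_Q]$. Its rank is at most
$$c:=\mathrm{rank}_\cO S_\xi(U).$$
Indeed, let $\sigma$ contribute to $M_Q^{\Delta_Q}$. Then $\sigma_\lambda$ embeds in an unramified principal series whose character lifts $\beta_\lambda$. Since $q_\lambda\equiv1$ and $\beta_\lambda$ has distinct eigenvalues, this principal series is irreducible. So $\sigma_\lambda$ is spherical, and the $\beta_\lambda$-part of $\sigma_\lambda^{\Iw}$ is a line.

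Apply Corollary \ref{cor-norm} at each $\lambda\in Q$ in turn. This gives $x_Q\in\Sigma(S'\cup Q)$ with $\Nm\,x_Q=(\prod_\lambda\cE_\lambda)x$, where $\Nm$ is now the norm of $\Delta_Q$. Away from $Q$ the vector $x_Q$ has the invariance properties of $x$. So, if $U$ was chosen small enough in terms of $x$ and $K_l$, the form $\cP(x_Q)$ has level $U_1(Q)$ for every $Q$. Let $y\in M_Q\otimes k$ be its component at $(\fn,\beta)$, placed in one summand of \eqref{eq-weight}. Each $\cE_\lambda$ is invertible on $M_Q\otimes k$, so
\begin{equation}\label{eq-y}
zy=0\qquad\text{and}\qquad\Nm\,y\neq0.
\end{equation}

\medskip\noindent\textit{Step 2: the deformation rings.} We deform $\rb$ with its polarization and with fixed multiplier. Let $R_v$ be the ring of unramified lifts at $v$. For any other $w\in S'$, let $R_w$ be the reduced $\cO$-flat quotient of the lifting ring cut out by the finitely many inertial types allowed by $U_w$, and by the Hodge types given by $\xi$ if $w\mid l$. Let $R_{\mathrm{loc}}$ be the completed tensor product of the $R_w$. Let $\nu_\infty$ be $[F:\Q]$ times the number of positive roots of $\widehat H$. By \cite[Theorem 3.3.2]{BG},
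$$\dim R_{\mathrm{loc}}/\varpi=|S'|\dim\widehat H+\nu_\infty.$$

Let $R_Q$ classify the deformations which are unramified outside $S'\cup Q$ and satisfy these local conditions. Let $R_Q^\square$ be the version framed at $S'$. As $H^0(\Gal_F,\fh)=0$, we have $R_Q^\square=R_Q[[Y_1,\dots,Y_j]]$ with $j=|S'|\dim\widehat H$.

Write $h^i$ for $\dim H^i$, and let $h^1_\perp$ be the dimension of the kernel in Corollary \ref{cor-tw}. The Greenberg--Wiles formula, applied as in \cite[\S3.2]{Ki}, shows that the number of generators of $R_Q^\square$ over $R_{\mathrm{loc}}$ is at most
$$h^1_\perp-h^0(\Gal_F,\fh(1))+\sum_{\lambda\in Q}h^0(F_\lambda,\fh(1))-\sum_{w\mid\infty}h^0(F_w,\fh).$$
The first two terms have sum at most zero. Each $\lambda$ contributes $r$, and by oddness the last sum is $\nu_\infty$. So $R_Q^\square$ is a quotient of
$$R_\infty=R_{\mathrm{loc}}[[X_1,\dots,X_{rh-\nu_\infty}]],\qquad\text{where}\quad\dim R_\infty/\varpi=\nu:=j+rh.$$
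The ring $R_\infty$ does not depend on $n$.

By Theorem \ref{thm-galois} and Carayol's lemma, $R_Q$ acts on $M_Q$ through the reduced Hecke algebra, as in \cite[Proposition 3.4.4]{CHT}. Local-global compatibility gives two further facts.
\begin{itemize}
\item At $\lambda\in Q$ the universal deformation is a sum of characters. Their restrictions to inertia define a map $\Delta_Q\to R_Q^\times$, which induces the given action on $M_Q$.
\item Evaluating $z$ on the characteristic polynomial of the universal Frobenius at $v$, with the twist of Theorem \ref{thm-galois}(2) removed, gives an element of $R_v/\varpi$. It acts on $M_Q/\varpi$ as $z$, and we denote it again by $z$.
\end{itemize}
The ring $R_v/\varpi$ is a completed local ring of the smooth irreducible variety $\widehat H\cdot\rb(\Frob_v)$. This variety dominates the variety of characteristic polynomials of Satake parameters. So $z$ is a nonzero element of the regular local ring $R_v/\varpi$, and
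\begin{equation}\label{eq-dim}
\dim R_\infty/(\varpi,z)\leq\nu-1.
\end{equation}

\medskip\noindent\textit{Step 3: the contradiction.} Put $\Lambda=k[\Delta_Q][[Y_1,\dots,Y_j]]$, with maximal ideal $\mathfrak b$. Put $M=M_Q\otimes_\cO k[[Y_1,\dots,Y_j]]$. This is a free $\Lambda$-module of rank at most $c$. It is also a module over $R=R_\infty\widehat\otimes_\cO k$, and the action of $\Lambda$ factors through the image of $R$. Let $\mathfrak a$ be the maximal ideal of $R$. Since $M/\mathfrak bM$ has dimension at most $c$, we have $\mathfrak a^cM\subset\mathfrak bM$. Hence $\mathfrak a^{ci}M\subset\mathfrak b^iM$ for all $i$.

By \eqref{eq-y}, $y\notin\mathfrak bM$, so $y$ is part of a $\Lambda$-basis of $M$. The $R$-submodule of $M/\mathfrak b^iM$ generated by $y$ therefore contains a copy of $\Lambda/\mathfrak b^i$. By \eqref{eq-y} again, it is a quotient of $R/(z,\mathfrak a^{ci})$. For $i\leq l^n$, the ring $\Lambda/\mathfrak b^i$ is a polynomial ring in $\nu$ variables truncated in degree $i$. Thus
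$$\binom{i+\nu-1}{\nu}\leq\dim_kR/(z,\mathfrak a^{ci}).$$
Neither side depends on $n$, so this holds for all $i$. By \eqref{eq-dim} the right side is $O(i^{\nu-1})$, which is absurd. This proves Theorem \ref{thm-tf}. \qed

\subsection{Genericity}

\begin{proof}[Proof of Theorem \ref{thm-para}]
Torsion freeness is Theorem \ref{thm-tf}. A nonzero $f\in S_G(K^v)_\fm^{K^\flat}$ generates an admissible representation $\pi$ of $G_v$. If $\pi$ were not generic, $f$ would be torsion by Corollary \ref{cor-torsion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Choose $\mathbf e$, or the global data $(\delta,\mu)$, so that at $v$ they are as in the remark following Lemma \ref{lem-deriv}. Let $f$ be in the kernel, and let $\pi$ be the $G_v$-module it generates. Twisted coinvariants are exact, so $f$ has zero image in $\pi_{N,\psi}$. By Lemma \ref{lem-cs}(2), $\pi_{N,\psi}=0$. By Corollary \ref{cor-torsion}, the $K^\flat$-fixed vector $f\otimes\phi^0$ is torsion. By Theorem \ref{thm-tf}, $f=0$.
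\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-deg}]
Here $\widehat G$ is $\Sp_{2n}$ or $\GL_d$, so \eqref{eq-perfect} holds. Let $(b_j)$ be the basis dual to $(a_i)$. If $\sum a_if_i=0$, then Lemma \ref{lem-cs}(1) gives
$$0=\Bigl[b_j\sum_ia_if_i\Bigr]=\sum_i[\partial(b_ja_i)f_i]=[f_j].$$
By Theorem \ref{thm-main}, $f_j=0$ for all $j$.
\end{proof}

\subsection{Level raising}

We recall Rodier's approximation of the Whittaker functor, in the generality of \cite{MW,Va}. Let $p$ be the residue characteristic of $v$, and $\overline B$ the Borel subgroup opposite to $TN$. There are compact open pro-$p$ subgroups $C_n=(C_n\cap N)(C_n\cap\overline B)$ of $G_v$, whose first factors exhaust $N$ and whose second factors shrink to $1$. Each carries a character which is $\psi$ on the first factor and trivial on the second. Let $e_n$ be the associated idempotent. For an irreducible $\Ql$-representation $\pi_v$, one has $\dim e_n\pi_v=\dim(\pi_v)_{N,\psi}$ for large $n$.

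\begin{proof}[Proof of Corollary \ref{cor-raise}]
Let $M$ be the $\fm$-part of the $\Zl$-valued automorphic forms of level $K^v$. Let $M'$ be the dual summand, whose maximal ideal is also generic. Write $K=K_v$.

Suppose that every constituent $\pi_v$ of $M[1/l]$ has an unramified parameter. These constituents have Iwahori fixed vectors, so there are finitely many. In an unramified packet, only the $K$-spherical member can be $\psi$-generic \cite{CS,Li}. Hence, for $e=e_n$ with $n$ large,
$$\mathrm{rank}\,eM\leq\mathrm{rank}\,M^K.$$
For such $n$ and any $K$-fixed vector $f$, the vector $ef$ is the twisted average of $f$ over $C_n\cap N$. So it has the same image as $f$ in the twisted coinvariants. By Theorem \ref{thm-main}, the map $e:M^K\to eM$ is injective after tensoring with $k$. It is therefore an isomorphism.

The same holds for $M'$ and $\psi^{-1}$. Fix a small open subgroup $K'\subset K$ which fixes $eM$ and its dual. By duality, the trace $\tr_{K/K'}:eM\to M^K$ is an isomorphism too. So the spherical Hecke operator $\tr_{K/K'}\circ\,e$ is invertible on $M^K$.

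On the other hand $(\Ind_P^{G_v}\chi)_{N,\psi}=0$, because $P$ is not minimal. So for large $n$ the idempotent $e$ kills the spherical vector of $\Ind_P^{G_v}\chi$. The operator $\tr_{K/K'}\circ\,e$ then vanishes on the corresponding system of eigenvalues. By hypothesis this system occurs in $M^K\otimes k$, a contradiction.
\end{proof}

\end{document}
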